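\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\d}{\,\mathrm{d}}

\begin{document}

\title[Steady states of the non-cutoff Boltzmann equation]{Steady states of the Boltzmann equation without cut-off in a slab, far from equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

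\begin{abstract}
We prove that the Boltzmann equation without cut-off has a steady solution between two diffusely reflecting plates, for arbitrary temperatures and tangential velocities of the plates and arbitrary total mass. This holds for $0<\gamma<1$ and $\gamma+2s<2$, and hence for all hard inverse-power laws. When $\gamma+2s>1$, the solution is moreover bounded, rapidly decaying, and H\"older continuous in the interior. No smallness and no macroscopic bounds are assumed. The estimates start from the normal pressure, which is constant across the slab.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Boltzmann equation in a slab}

A gas between two parallel plates, which are kept at different temperatures or slide past each other, is the basic example of a system held out of equilibrium by its boundary. Its steady states are described by
\begin{equation}\label{eq:B}
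v_1\partial_x f=Q(f,f)\quad\text{in }(0,1)\times\R^3,
\end{equation}
where $f(x,v)\ge0$ is the density of particles with position $x$ and velocity $v=(v_1,v_2,v_3)$. Here
\[
Q(f,f)(v)=\int_{\R^3}\int_{\Sp}(f'f'_*-ff_*)\,B\d\sigma\d v_*,\qquad v',\,v'_*=\frac{v+v_*}2\pm\frac{|v-v_*|}{2}\sigma,
\]
and $f_*,f',f_*'$ are the values of $f$ at $v_*,v',v_*'$. We write $r=|v-v_*|$ and denote by $\theta$ the angle between $v-v_*$ and $\sigma$. For long-range interactions, and after the usual symmetrization, the kernel is
\begin{equation}\label{eq:kernel}
B=r^\gamma b(\cos\theta),\qquad b(\cos\theta)\asymp\theta^{-2-2s}\,\1_{\{0<\theta\le\pi/2\}}.
\end{equation}
Throughout the paper we assume
\begin{equation}\label{eq:range}
0<\gamma<1,\qquad 0<s<1,\qquad \gamma+2s<2.
\end{equation}
This includes all hard inverse-power laws, for which $\gamma=1-4s$ and $s<\frac14$.

The plates $x=0$ and $x=1$ have temperatures $T_0,T_1>0$ and velocities $\bar u_0,\bar u_1\perp e_1$. With the notation $t_\pm=\max\{\pm t,0\}$, let
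\[
M_j(v)=c_j\exp\Big(-\frac{|v-\bar u_j|^2}{2T_j}\Big),\qquad \int_{\R^3}(v_1)_\pm M_j\d v=1 .
\]
Diffuse reflection means that
\begin{equation}\label{eq:BC}
f(0,v)=J_0M_0(v)\ \text{ if }v_1>0,\qquad f(1,v)=J_1M_1(v)\ \text{ if }v_1<0,\qquad \int_{\R^3}v_1f\d v=0
\end{equation}
for some $J_0,J_1\ge0$. The last condition says that each plate emits as much mass as it receives. Finally, one prescribes the total mass
\begin{equation}\label{eq:mass}
\int_0^1\int_{\R^3}f\d v\d x=m>0,
\end{equation}
which plays the role of the inverse Knudsen number.

\subsection{Steady states far from equilibrium}

Much of the theory of steady states is perturbative and assumes an angular cut-off; see \cite{ELM94,EGKM13,DLY,Med26} and the survey \cite{EM20}. For large data in a slab, Arkeryd, Cercignani, and Illner \cite{ACI91} constructed measure solutions for a truncated collision operator. The truncation was removed by Arkeryd and Nouri \cite{AN98,AN00}, whose theorem says, roughly:

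\vspace{2mm}

\emph{If $b$ is integrable, then \eqref{eq:B}--\eqref{eq:BC} has an $L^1$ solution with any prescribed weighted mass.}

\vspace{2mm}

Their proof is based on weak compactness and gives no pointwise bounds. Moreover, $b$ is not integrable for any inverse-power law.

Without cut-off, the evolution problem between two plates has been solved near a Maxwellian, for in-flow and specular conditions \cite{DLSS21}. Far from equilibrium, there is the regularity theory of Imbert and Silvestre \cite{Sil16,IS20,IS22}, and there are pointwise bounds in domains \cite{OS23,IL25}. These results are conditional: they assume that the mass, energy, and entropy densities are bounded at every point. For a steady state, the $H$-theorem does not even bound the total entropy. It only controls the entropy flux and the entropy production. As far as we know, the following question has remained open:
\[
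\begin{array}{c}
\textit{Does the Boltzmann equation without cut-off have steady states}\\
\textit{for arbitrary boundary data, and can they be taken bounded?}
\end{array}
\]

\subsection{Our results}

We use the weak form
\[
\int Q(f,f)\varphi\d v=\frac12\iint ff_*\,\cA\varphi\d v\d v_*,\qquad \cA\varphi=\mathrm{p.v.}\int_{\Sp}(\varphi'+\varphi'_*-\varphi-\varphi_*)B\d\sigma .
\]
For $\varphi\in C^2_c$ one has $|\cA\varphi|\le Cr^2$; see \eqref{eq:Abound}.

\begin{definition}\label{def:sol}
A function $f\ge0$ is a \emph{solution} of \eqref{eq:B}--\eqref{eq:BC} if $(1+|v|^2)f$ and $r^2ff_*$ are integrable in all their variables, $\int v_1f\d v=0$ for a.e.\ $x$, and there are $J_0,J_1\ge0$ such that
\[
\iint v_1f\,\partial_x\varphi+\frac12\iiint ff_*\,\cA\varphi+J_0\int (v_1)_+M_0\,\varphi(0,\cdot)+J_1\int (v_1)_-M_1\,\varphi(1,\cdot)=0
\]
for all $\varphi\in C^\infty_c([0,1]\times\R^3)$ vanishing on $\{x=0,\,v_1<0\}\cup\{x=1,\,v_1>0\}$.
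\end{definition}

In particular, no renormalization or defect measure is involved. Our first result gives existence in the whole range \eqref{eq:range}.

\begin{theorem}\label{thm:exist}
Assume \eqref{eq:kernel} and \eqref{eq:range}. Then, for any $T_0,T_1>0$, any $\bar u_0,\bar u_1\perp e_1$, and any $m>0$, there is a solution of \eqref{eq:B}--\eqref{eq:BC} satisfying \eqref{eq:mass}.
\end{theorem}

It is deduced from our main result, which provides unconditional pointwise bounds.

\begin{theorem}\label{thm:main}
Assume in addition that $\gamma+2s>1$. Then the solution in Theorem~\ref{thm:exist} can be chosen so that, for every $q\ge0$,
\[
\big\|(1+|v|)^qf\big\|_{L^\infty((0,1)\times\R^3)}\le C_q ,
\]
with $C_q$ depending only on $q$, $B$, $m$, $T_0$, $T_1$, $\bar u_0$, $\bar u_1$. Moreover, $f$ is locally H\"older continuous in $(0,1)\times\R^3$.
\end{theorem}

Hard inverse-power laws have $\gamma+2s<1$. For them we therefore obtain existence, but we do not prove boundedness. We also make no claim about uniqueness, stability, or higher regularity.

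\subsection{Strategy of the proof}

The idea of using the pressure in place of the entropy density is due to Fern\'andez-Real, Ros-Oton, and Weidner \cite{FRW24}. They showed that the $L^\infty$ estimate for the evolution problem does not need the entropy density. It suffices to control observables that are linear in $f$, namely mass, pressure, and a moment. Their proof interpolates between a stronger norm and these observables, and then absorbs the stronger norm.

In \cite{FRW24} the bounds on the observables are hypotheses. In a slab, however, every observable of the form $\int v_1\varphi f\d v$ is a flux, and can be estimated \emph{at every point} by integrating the equation in $x$. In particular, the normal pressure
\[
p=\int_{\R^3}v_1^2f\d v
\]
is constant. The density is not a flux, so the theorem of \cite{FRW24} cannot be applied directly. What has to be excluded is a dense layer of particles with $v_1\approx0$.

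\subsubsection{Macroscopic bounds}
Our bound on the observables themselves also involves interpolation and absorption. The stronger norm is
\[
Z=\sup_{0<\delta\le1}\ \sup_{x}\ \delta^\beta\int_{\{|v_1|\ge\delta\}}|v_1|f\d v
\]
for a suitable $\beta>0$. Using a Hardy inequality on the collision spheres, we prove that
\[
Z\le \eta Z+C_\eta(1+p)\qquad\text{for every }\eta>0 .
\]
This bounds $\int|v_1|^af\d v$ at every point, for some $a<\gamma+2s$.

\subsubsection{From macroscopic to pointwise bounds}
Next we show that this degenerate observable can replace the mass and the energy in the $L^\infty$ estimate. The H\"older estimate used in \cite{FRW24} is not yet available, because its constants depend on the density. We argue instead at a maximum point of $(1+|v|^2)^{q/2}f$, as in \cite{Sil16,IMS20}. The argument applies to a discrete version of \eqref{eq:B}, which we can then solve by degree theory.

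The condition $\gamma+2s>1$ has a heuristic explanation. A cluster of slow particles with velocity spread $\delta$ and bounded flux has density at most $\delta^{-1}$, so its internal collision rate is at most $\delta^{\gamma-1}$. The rest of the gas disperses it at rate $\delta^{-2s}$, which is larger precisely when $\gamma+2s>1$.

\subsubsection{Related results}
Several other ingredients have precedents. Arkeryd and Nouri \cite{AN98,AN00} controlled small $v_1$ and large values of $f$ by combining the entropy production with a lower bound transported from the boundary. Cercignani \cite{Cer05} tested the one-dimensional equation with a power of $v_1$ to recover the tangential velocities. The entropy production is used as a Dirichlet form for $\sqrt{ff_*}$ in \cite{Vil98}; see also \cite{ISV} for the reduction to collision spheres. Let us finally mention two recent works on neighbouring problems: \cite{KS26} on boundary-driven steady states of the Landau equation, and \cite{Zhu26} on pointwise bounds for hard spheres in one space dimension.

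\subsection{Outline}

Section~\ref{sec:prelim} introduces the discrete problem and its limits, and Section~\ref{sec:aux} contains two auxiliary lemmas. The macroscopic bounds are proved in Section~\ref{sec:macro} and the pointwise bound in Section~\ref{sec:point}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Theorem~\ref{thm:exist} in Section~\ref{sec:weak}.

\section{Preliminaries}\label{sec:prelim}

We write $\br v=(1+|v|^2)^{1/2}$, $\|g\|_q=\sup\br v^q|g|$, and $\cB^\pm=B_1(\pm4e_1)$. A constant is \emph{universal} if it depends only on $\gamma$, $s$, the constants in \eqref{eq:kernel}, $M_0$, $M_1$, and $m$.

\subsection{The collision operator}

For $\eps\ge0$ let $b_\eps=b\,\1_{\{\tan(\theta/2)\ge\eps\}}$, and define $B_\eps$, $Q_\eps$, $\cA_\eps$ accordingly. For $\eps>0$ we split
\[
Q_\eps(f,f)=Q^+_\eps(f,f)-fL_\eps f,\qquad L_\eps f=\|b_\eps\|_{L^1(\Sp)}\,f*|\cdot|^\gamma .
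\]
The entropy production is
\[
D_\eps(f)=\frac14\iiint(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}\,B_\eps\ \ge\ \iiint\Big(\sqrt{f'f'_*}-\sqrt{ff_*}\Big)^2B_\eps,\qquad D=D_0 .
\]

By symmetry, $\int(v'-v)b_\eps\d\sigma=-c'_\eps(v-v_*)$ with $0\le c'_\eps\le C$. Hence, in terms of the Taylor remainder $R(v,v')=\varphi(v')-\varphi(v)-\nabla\varphi(v)\cdot(v'-v)$,
\begin{equation}\label{eq:Taylor}
r^{-\gamma}\cA_\eps\varphi=-c'_\eps\big(\nabla\varphi(v)-\nabla\varphi(v_*)\big)\cdot(v-v_*)+\int_{\Sp}\big(R(v,v')+R(v_*,v_*')\big)b_\eps\d\sigma .
\end{equation}
Since $|v'-v|\le r\theta$, it follows that, uniformly in $\eps\ge0$,
\begin{equation}\label{eq:Abound}
|\cA_\eps\varphi|\le C_\alpha[\nabla\varphi]_{C^{0,\alpha}(\R^3)}\,r^{1+\gamma+\alpha}\qquad\text{if }\alpha\in(0,1]\text{ and }1+\alpha>2s .
\end{equation}
For such $\varphi$, the function $\cA\varphi$ is continuous and $\cA_\eps\varphi\to\cA\varphi$ pointwise. By \eqref{eq:range} we may take $\alpha=1-\gamma$, which gives the power $r^2$.

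In Carleman coordinates $w=v'_*-v$, $h=v'-v$ (see \cite{Sil16}),
\[
Q^+_\eps(f,f)(v)=\int_{\R^3}f(v+w)\int_{h\perp w}f(v+h)\,k_\eps\d h\d w .
\]
The kernel $k_\eps$ depends only on $|w|$ and $|h|$, and
\begin{equation}\label{eq:k}
k_\eps\asymp|w|^{\gamma+2s}|h|^{-2-2s}\,\1_{\{\eps|w|\le|h|\le|w|\}} .
\end{equation}
The cancellation lemma of \cite{ADVW00} gives constants $0\le c_\eps\le C$ such that
\begin{equation}\label{eq:Carleman}
Q_\eps(f,f)(v)=\int_{\R^3}f(v+w)\Big(\int_{h\perp w}\big(f(v+h)-f(v)\big)k_\eps\d h+c_\eps|w|^\gamma f(v)\Big)\d w .
\end{equation}
We also need the standard identities
\begin{equation}\label{eq:swap}
\int_{\R^3}\int_{h\perp w}g\d h\d w=\int_{\R^3}\int_{w\perp h}g\,\frac{|w|}{|h|}\d w\d h,\qquad
\int_{\Sp}\int_{h\perp e}g(h)\d h\d e=2\pi\int_{\R^3}\frac{g(h)}{|h|}\d h .
\end{equation}

\subsection{The discrete problem}

If $v_1\partial_xf=\lambda Q(f,f)$, then $\lambda f$ solves \eqref{eq:B}. We use this to normalize the total incoming flux to one, at the price of an unknown parameter $\lambda$. We then discretize in $x$ by an upwind scheme with a small viscosity. Let $I\ge2$ be an integer, and set
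\[
\eps=1/I,\qquad \alpha_\pm(v)=(v_1)_\pm+\eps\br v .
\]

\begin{definition}
A \emph{discrete solution} consists of $\lambda\ge0$, $J\in[0,1]$, and continuous functions $f_1,\dots,f_I\ge0$ on $\R^3$ with $\|f_i\|_{10}<\infty$ and $\lambda\eps\sum_{i=1}^I\int f_i\le m$, such that
\begin{equation}\label{eq:disc}
\alpha_+(f_i-f_{i-1})+\alpha_-(f_i-f_{i+1})=\eps\lambda\, Q_\eps(f_i,f_i),\qquad 1\le i\le I,
\end{equation}
where $f_0=JM_0$ and $f_{I+1}=(1-J)M_1$.
\end{definition}

We set $f(x,\cdot)=f_i$ for $x\in((i-1)\eps,i\eps]$, $f(0,\cdot)=f_1$, and $\|f\|_q=\max_{1\le i\le I}\|f_i\|_q$. The discrete fluxes $\Phi_i[\varphi]=\int(\alpha_+f_i-\alpha_-f_{i+1})\varphi\d v$, $0\le i\le I$, satisfy
\begin{equation}\label{eq:discflux}
\Phi_i[\varphi]-\Phi_{i-1}[\varphi]=\eps\lambda\int Q_\eps(f_i,f_i)\varphi\d v .
\end{equation}

\begin{lemma}\label{lem:disc}
Every discrete solution has the following properties.
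\begin{itemize}
\item[(i)] $\lambda\int_0^1D_\eps(f)\d x\le C_*$, where $C_*$ depends only on $M_0$ and $M_1$.
\item[(ii)] If $\lambda\iint f\br v^2\le W$, then $f\ge c_*(W)>0$ on $[0,1]\times\cB^+$ or on $[0,1]\times\cB^-$. The constant depends only on $W$, $M_0$, $M_1$, $\gamma$, and the upper bound in \eqref{eq:kernel}.
\item[(iii)] For each $\Lambda$ there is $\delta_\Lambda>0$ such that $\iint f\ge\delta_\Lambda$ whenever $\|f\|_{10}\le\Lambda$ and $\eps\le\delta_\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Dropping $Q_\eps^+$ in \eqref{eq:disc} gives $f_i\ge cf_{i\pm1}$ for some non-universal $c>0$. Thus $f_i>0$ and $|\log f_i|\le C\br v^2$, which justifies the integrations below.

(i) Since $\Phi_I[\br v^2]=\Phi_0[\br v^2]$, we have $\int(\alpha_+f_I+\alpha_-f_1)\br v^2\le C$. Let $\Psi(t)=t\log t$. We multiply \eqref{eq:disc} by $\Psi'(f_i)$, integrate, and sum over $i$. By convexity,
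\[
\lambda\int_0^1D_\eps(f)\d x\le\int\alpha_+\big(\Psi(f_0)-\Psi(f_I)\big)+\alpha_-\big(\Psi(f_{I+1})-\Psi(f_1)\big)\d v .
\]
The right-hand side is bounded, because $-\Psi(t)\le|v|^2t+e^{-|v|^2}$.

(ii) By symmetry we may assume $J\ge\frac12$. Let $A_i=\eps\lambda\int f_i\br v^2$. By \eqref{eq:k}, for $|v|\le6$ and $\eta>0$,
\begin{equation}\label{eq:jumps}
\eps\lambda\int f_i(v+w)\int_{h\perp w}\min\{|h|^2,\eta^2\}\,k_\eps\d h\d w\le C_1A_i\,\eta^{2-2s}.
\end{equation}
Fix $\eta$ so that $C_1W\eta^{2-2s}=\frac12$, and define, for $0\le i\le I$,
\[
\zeta(v)=1-\tfrac14|v-4e_1|^2,\qquad y_i=C_1\eta^{2-2s}\sum_{1\le j\le i}A_j\le\tfrac12,\qquad \kappa_i=\inf_{\{\zeta>y_i\}}\frac{f_i}{\zeta-y_i}.
\]
Then $\kappa_0\ge c$, and $f_i\ge\kappa_i(\zeta-y_i)$ in all of $\R^3$.

Let $i\ge1$. As $f_i$ is positive and continuous, the infimum is attained at some $v\in B_2(4e_1)$. In \eqref{eq:Carleman} we bound $f_i(v+h)-f_i(v)$ from below by $\kappa_i(\zeta(v+h)-\zeta(v))$ if $|h|\le\eta$, and by $-f_i(v)$ otherwise. The term linear in $h$ integrates to zero, so \eqref{eq:jumps} yields
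\[
\eps\lambda\, Q_\eps(f_i,f_i)(v)\ge-\kappa_i(y_i-y_{i-1})-C_1\eta^{-2s}A_if_i(v).
\]
At this point $\alpha_+\ge1$ and $\alpha_-\le7\eps$. Hence, with $E_i=7\eps+C_1\eta^{-2s}A_i$, equation \eqref{eq:disc} gives
\[
\kappa_{i-1}(\zeta(v)-y_{i-1})\le f_{i-1}(v)\le(1+E_i)f_i(v)+\kappa_i(y_i-y_{i-1})\le(1+E_i)\kappa_i(\zeta(v)-y_{i-1}).
\]
Therefore $\kappa_i\ge\kappa_0\exp(-7-C_1\eta^{-2s}W)$ for all $i$. Finally, $\zeta-y_i\ge\frac14$ on $\cB^+$.

(iii) The quantity
\[
\Phi_i[v_1]=\int\big((v_1)_+^2f_i+(v_1)_-^2f_{i+1}\big)\d v+O(\eps(1+\Lambda))
\]
does not depend on $i$. Evaluating it at $i=0$ or at $i=I$, we find $\int v_1^2(f_i+f_{i+1})\ge c$ for all $i$, if $\eps$ is small. Since $f\le\Lambda\br v^{-10}$, the claim follows.
\end{proof}

\subsection{Admissible solutions}

The macroscopic bounds will be proved for limits of discrete solutions. The next definition lists the properties that we use.

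\begin{definition}\label{def:adm}
An \emph{admissible solution} consists of $\lambda\ge0$, $J\in[0,1]$, and a weak-$*$ continuous map $[0,1]\ni x\mapsto f(x,\cdot)\in L^\infty(\R^3)$, with $f\ge0$ and $\br v^{10}f$ bounded, such that:
\begin{itemize}
\item[(A1)] $f(0,v)=JM_0$ for $v_1>0$, $f(1,v)=(1-J)M_1$ for $v_1<0$, and $\lambda\iint f\le m$.
\item[(A2)] For all $\varphi$ as in \eqref{eq:Abound} and all $x\in[0,1]$,
\[
\int v_1\varphi f(x,v)\d v-\int v_1\varphi f(0,v)\d v=\frac\lambda2\int_0^x\iint ff_*\,\cA\varphi .
\]
\item[(A3)] $\lambda\int_0^1D(f)\d x\le C_*$.
\item[(A4)] If $\lambda\iint f\br v^2<W$, then $f\ge c_*(W)$ on $[0,1]\times\cB^+$ or on $[0,1]\times\cB^-$.
\end{itemize}
\end{definition}

By (A1), (A2), and the density of sums of products $\chi(x)\varphi(v)$, the function $\lambda f$ satisfies the integral identity of Definition~\ref{def:sol} with $J_0=\lambda J$ and $J_1=\lambda(1-J)$.

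\begin{lemma}\label{lem:limit}
Let $(f^\eps,\lambda_\eps,J_\eps)$ be discrete solutions with $\eps\to0$ and $\|f^\eps\|_{10}\le\Lambda$. Then there is an admissible solution $(f,\lambda,J)$ such that, along a subsequence, $\lambda_\eps\to\lambda$, $J_\eps\to J$, and
\begin{equation}\label{eq:unif}
\int\psi f^\eps\d v\to\int\psi f\d v\quad\text{uniformly in }x\in[0,1],\quad\text{whenever }\br v^{-10}\psi\in L^1(\R^3).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:disc}(iii), $\lambda_\eps$ is bounded. Let $\psi\in C_c^\infty(\{v_1>0\})$. Then $\int\psi f^\eps_i=\Phi_i[\psi/v_1]+O(\eps)$ for $0\le i\le I$. Hence \eqref{eq:discflux} and \eqref{eq:Abound} give
\[
\Big|\int\psi\,(f^\eps_i-f^\eps_j)\d v\Big|\le C\eps(1+|i-j|),\qquad0\le i,j\le I.
\]
For $\psi\in C_c^\infty(\{v_1<0\})$ the same holds with $1\le i,j\le I+1$. These two classes span a dense subspace of $L^1(\br v^{-10}\d v)$, so the Arzel\`a--Ascoli argument yields \eqref{eq:unif} and (A1).

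It follows that $f^\eps f^\eps_*\to ff_*$ weakly in $L^1(\br v^3\br{v_*}^3\d v\d v_*)$ for every $x$. Summing \eqref{eq:discflux} and passing to the limit, we obtain (A2). For fixed $\eps_0>0$, the functional $D_{\eps_0}$ is convex and lower semicontinuous in $ff_*$, and $D_{\eps_0}\le D_\eps$ if $\eps\le\eps_0$. Thus (A3) follows from Lemma~\ref{lem:disc}(i), Fatou's lemma, and monotone convergence as $\eps_0\to0$. Finally, (A4) follows from Lemma~\ref{lem:disc}(ii).
\end{proof}

\section{Auxiliary lemmas}\label{sec:aux}

The first lemma is a Hardy inequality relative to a circle of latitude, with a constant that does not depend on the circle. For $G\in L^2(\Sp)$ and $\sigma\in\Sp$, let
\[
\cE(G)=\int_{\Sp}\int_{\Sp}\big(G(\sigma)-G(\sigma')\big)^2b(\sigma\cdot\sigma')\d\sigma\d\sigma',\qquad\vartheta=\arccos\sigma_1 .
\]

\begin{lemma}\label{lem:Hardy}
Let $0<\nu<\min\{2s,1\}$. For all $\vartheta_0\in[0,\pi]$ and $\ell\in(0,1]$,
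\begin{equation}\label{eq:Hardy}
\int_{\Sp}G^2\Big(\frac{\ell}{|\vartheta-\vartheta_0|}\Big)^\nu\d\sigma\le C\big(\ell^{2s}\cE(G)+\|G\|_{L^2}^2\big).
\end{equation}
Moreover, if $E\subset\Sp$ and $|E|\ge\frac12|\Sp|$, then
\begin{equation}\label{eq:Poincare}
\|G\|^2_{L^2}\le C\cE(G)+C\int_EG^2\d\sigma .
\end{equation}
The constants depend only on $\nu$ and the lower bound in \eqref{eq:kernel}.
\end{lemma}

\begin{proof}
Let $[G]^2=\iint(G(\sigma)-G(\sigma'))^2|\sigma-\sigma'|^{-2-2s}$. Joining distant points through two intermediate points, and averaging over the latter, we see that $[G]^2\le C\cE(G)$. Then \eqref{eq:Poincare} follows by integrating $G(\sigma)^2\le2(G(\sigma)-G(\sigma'))^2+2G(\sigma')^2$ over $\Sp\times E$.

Let $P_tG(\sigma)$ be the average of $G$ over the cap of radius $t$ centered at $\sigma$, and let $\Sigma_\delta=\{|\vartheta-\vartheta_0|\le\delta\}$. This band meets any cap of radius $t$ in a set of area at most $C\delta t$. By Fubini's theorem,
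\[
\int_{\Sigma_\delta}P_tg\le C\,\frac\delta t\int_{\Sp}g\qquad\text{for all }g\ge0 .
\]
Set $g_t(\sigma)=t^{-2}\int_{\{|\sigma'-\sigma|\le3t\}}(G(\sigma)-G(\sigma'))^2\d\sigma'$, so that $\int g_t\le Ct^{2s}[G]^2$. Jensen's inequality gives
\[
|G-P_\delta G|^2\le Cg_\delta,\qquad|P_tG-P_{2t}G|^2\le CP_tg_t,\qquad|P_\ell G|^2\le P_\ell(G^2).
\]
Fix $\nu'\in(\nu,\min\{2s,1\})$ and let $\delta=2^{-j}\ell$ with $j\ge0$. Telescoping over $t=\delta,2\delta,\dots,\ell$, we get
\[
\|G\|_{L^2(\Sigma_\delta)}\le C[G]\sum_t\Big(\frac\delta t\Big)^{1/2}t^s+C\Big(\frac\delta\ell\Big)^{1/2}\|G\|_{L^2}\le C2^{-j\nu'/2}\big(\ell^s[G]+\|G\|_{L^2}\big).
\]
We square, multiply by $2^{j\nu}$, and sum over $j$ to obtain \eqref{eq:Hardy}.
\end{proof}

The second lemma is a variant of Lions' compactness theorem for the gain term \cite{Lio94}.

\begin{lemma}\label{lem:gain}
Let $\eps>0$ and $q\ge10$. Then $\|Q^+_\eps(f,g)\|_{q-\gamma}\le C_{\eps,q}\|f\|_q\|g\|_q$. Moreover, the functions $Q_\eps^+(f,f)$ with $\|f\|_q\le1$ are locally equicontinuous.
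\end{lemma}

\begin{proof}
If $h\perp w$, then $|v+w|^2+|v+h|^2\ge|v|^2$. Hence one of the two factors in $Q^+_\eps$ is bounded by $C\br v^{-q}$ times its norm. The other one is integrated by means of \eqref{eq:swap} and the bounds
\[
\int_{h\perp w}k_\eps\d h\le C_\eps|w|^\gamma,\qquad\int_{w\perp h}k_\eps\frac{|w|}{|h|}\d w\le C_\eps|h|^\gamma .
\]
This proves the estimate.

Up to an error that vanishes as $\delta\to0$, uniformly in $f$ and locally uniformly in $v$, we may restrict the integration to $\delta\le|w|\le1/\delta$. What remains is $(\tau_vf,K\tau_vf)_{L^2}$, where $\tau_vf=f(v+\cdot)$ and
\[
Kg(w)=\1_{\{\delta\le|w|\le1/\delta\}}\int_{h\perp w}g(h)\,k_\eps\d h .
\]
In polar coordinates, $K$ is the tensor product of a radial Hilbert--Schmidt operator and the Funk transform on $\Sp$. The eigenvalues of the latter are $2\pi$ times the values of the Legendre polynomials at zero, which tend to zero. So $K$ is compact on $L^2(\R^3)$. Consequently $\tau_y^*K\tau_y\to K$ in operator norm as $y\to0$, which is the desired equicontinuity.
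\end{proof}

\section{Proof of the macroscopic bounds}\label{sec:macro}

This section is devoted to the following estimate. Its constants do not depend on the qualitative bound for $\br v^{10}f$.

\begin{proposition}\label{prop:macro}
Let $\gamma+2s>1$. There are universal constants $a\in(1,\gamma+2s)$ and $C$ such that every admissible solution satisfies
\[
\lambda\iint f\br v^2\le C\qquad\text{and}\qquad\sup_{x\in[0,1]}\int\big(|v_1|^a+v_1^2\big)f\d v\le C .
\]
\end{proposition}

We fix an admissible solution and introduce the measure on pairs
\[
\mathrm d\Pi=\lambda ff_*\d v\d v_*\d x .
\]
The next two lemmas do not require $\gamma+2s>1$.

\begin{lemma}\label{lem:pressure}
The pressure $p=\int v_1^2f\d v$ does not depend on $x$. With universal constants,
\[
c\le p\le C,\qquad\int r^2\d\Pi\le C,\qquad\sup_x\int v_1^2|v|^{1-\gamma}f\d v\le C,\qquad\lambda+\lambda\iint f\br v^2\le C .
\]
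\end{lemma}

\begin{proof}
By (A2) with $\varphi=\br v^2$, the outgoing flux of $\br v^2$ equals the incoming one. Therefore
\begin{equation}\label{eq:wall}
\int|v_1|\br v^2\big(f(0,v)+f(1,v)\big)\d v\le C .
\end{equation}
By (A2) with $\varphi=v_1$, the pressure is constant. It is bounded above by \eqref{eq:wall}, and $p\ge c\max\{J,1-J\}$ by (A1).

Next, let $\varphi=|v_1|^{2-\gamma}$ and $z=|v_1|+|v_{*,1}|$. Since $\varphi$ is convex, the remainders in \eqref{eq:Taylor} are nonnegative. We keep only $R(v,v')$ on the zone $\frac\pi4\le\theta\le\frac\pi2$, and use
\[
R(v,v')\ge|v_1'|^{2-\gamma}-z^{2-\gamma}-2z^{1-\gamma}r .
\]
This zone covers more than a third of $\Sp$. The set where $|v_1'|<r/8$ covers at most a quarter, because $\sigma_1$ is uniformly distributed in $[-1,1]$. By Young's inequality,
\[
\cA\varphi\ge cr^2-Cr^\gamma z^{2-\gamma}-Cr^{1+\gamma}z^{1-\gamma}\ge\tfrac c2r^2-Cz^2 .
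\]
Now (A2) and \eqref{eq:wall} give $\int r^2\d\Pi\le C+Cpm\le C$.

The gradient of $\varphi=v_1|v|^{1-\gamma}$ is globally $(1-\gamma)$-H\"older continuous, so $|\cA\varphi|\le Cr^2$. Thus (A2) yields the third bound.

In particular, $p\le R^2\int_{B_R}f+CR^{\gamma-1}$ for all $R$. Hence there is a universal $R$ such that $\int_{B_R}f\d v\ge c$ for every $x$, and so $c\lambda\le m$. Finally, $|v|\le2r$ if $|v|\ge2R$ and $v_*\in B_R$. Therefore
\[
\lambda\iint f\br v^2\le\br{2R}^2m+C\int r^2\d\Pi\le C .\qedhere
\]
\end{proof}

We now parametrize pairs by $v,\,v_*=V\pm\frac r2\sigma$, so that a collision only changes $\sigma$. For fixed $(x,V,r)$, let $G(\sigma)=\sqrt{ff_*}$. Setting $\mathrm d\mu=\lambda r^2\d r\d V\d x$, we have, by (A3),
\begin{equation}\label{eq:spheres}
\mathrm d\Pi=G^2\d\sigma\d\mu,\qquad\int r^\gamma\cE(G)\d\mu\le C_* .
\end{equation}
On each sphere $v_1=V_1+\frac r2\cos\vartheta$. Let $\vartheta_0\in[0,\pi]$ be the angle at which $|v_1|$ is smallest, and put $d=|\vartheta-\vartheta_0|$. Then $|v_1|\ge\frac r2|\cos\vartheta-\cos\vartheta_0|$. Since the sine is concave on $[0,\pi]$, this implies
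\begin{equation}\label{eq:d}
|v_1|\ge\tfrac14\,r\,d\sin\vartheta\qquad\text{and}\qquad|v_1|\ge c\,r\,d^2 .
\end{equation}

\begin{lemma}\label{lem:slow}
For $0<\nu<\min\{2s,1\}$ we have $\lambda\iint f|v_1|^{-\nu}\d v\d x\le C_\nu$.
\end{lemma}

\begin{proof}
By (A4) and Lemma~\ref{lem:pressure}, $f\ge c$ on $[0,1]\times\cB$, where $\cB$ is $\cB^+$ or $\cB^-$. Let $|v_1|\le1$. Then $r\ge1$ for all $v_*\in\cB$. The number $r\sin\vartheta$ is the distance from $v_*$ to the line $v+\R e_1$, so it is at least $\frac14$ for half of the points $v_*\in\cB$. For those points, \eqref{eq:d} gives $d\le16|v_1|$. Using \eqref{eq:Hardy} with $\ell=1$, we obtain
\[
\lambda\iint_{\{|v_1|\le1\}}f|v_1|^{-\nu}\le C\int_{\{r\ge1\}}d^{-\nu}\d\Pi\le C\int_{\{r\ge1\}}\big(\cE(G)+\|G\|^2_{L^2}\big)\d\mu .
\]
This is bounded by \eqref{eq:spheres} and Lemma~\ref{lem:pressure}. The region $|v_1|>1$ contributes at most $m$.
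\end{proof}

With these two lemmas we can carry out the absorption argument.

\begin{proof}[Proof of Proposition~\ref{prop:macro}]
Since $\gamma>0$ and $\gamma+2s>1$, we can fix $\nu$ with $1-\gamma<\nu<\min\{2s,1\}$. Set $\beta=2s-\nu$ and
\[
Y(\delta)=\sup_x\int_{\{|v_1|\ge\delta\}}|v_1|f\d v,\qquad Z=\sup_{0<\delta\le1}\delta^\beta\,Y(\delta).
\]
Note that $Z<\infty$, because $\br v^{10}f$ is bounded.

{\bf Step 1: the flux estimate.} Let $\delta\in(0,1]$ and $\varphi=v_1(v_1^2+\delta^2)^{-1/2}$. Write $\Delta=\varphi'+\varphi'_*-\varphi-\varphi_*$ and $G'=\sqrt{f'f'_*}$. By symmetry,
\[
\iint ff_*\,\cA_\eps\varphi=-\frac12\iiint(G'-G)(G'+G)\,\Delta\,B_\eps .
\]
We apply Young's inequality and let $\eps\to0$. As $v_1\varphi\ge\frac12|v_1|\1_{\{|v_1|\ge\delta\}}$, we deduce from (A2), (A3), and \eqref{eq:wall} that
\[
Y(\delta)\le C+C\int r^\gamma\,\Gamma\d\Pi,\qquad\text{where}\quad\Gamma=\int_{\Sp}(\varphi'-\varphi)^2\,b(\sigma\cdot\sigma')\d\sigma' .
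\]
Regard $\varphi$ as a function on the sphere. It is bounded by one, and by \eqref{eq:d},
\[
|\nabla_\sigma\varphi|\le\frac{r\sin\vartheta}{2(v_1^2+\delta^2)^{1/2}}\le\min\Big\{\frac r\delta,\frac2d\Big\}.
\]
Splitting the integral at the angle $\delta/r$, or at the angle $d/2$, we find
\[
\Gamma\le C\min\{r/\delta,1/d\}^{2s}\le C(r/\delta)^\beta d^{-\nu}.
\]
Consequently,
\begin{equation}\label{eq:Z1}
Z\le C+C\int r^{\gamma+\beta}d^{-\nu}\d\Pi .
\end{equation}

{\bf Step 2: the Hardy inequality.} For $r\ge1$ we use \eqref{eq:Hardy} with $\ell=1/r$. Since $\gamma+2s<2$,
\[
\int_{\{r\ge1\}}r^{\gamma+\beta}d^{-\nu}\d\Pi\le C\int r^\gamma\cE(G)\d\mu+C\int_{\{r\ge1\}}r^{\gamma+2s}\d\Pi\le C .
\]
For $r\le1$ we use \eqref{eq:Hardy} with $\ell=1$, followed by \eqref{eq:Poincare}. We take $E=\{|v_1|\ge r/8,\ |v_{*,1}|\ge r/8\}$, which covers at least half of each sphere. By the symmetry between $v$ and $v_*$, \eqref{eq:Z1} becomes
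\begin{equation}\label{eq:Z2}
Z\le C+C\int_{\{r\le1,\ r/8\le|v_1|\le|v_{*,1}|\}}r^{\gamma+\beta}\d\Pi .
\end{equation}

{\bf Step 3: interpolation and absorption.} Let $\delta_0\in(0,1)$. We estimate the integral in $v_*$ by $Z$ or by the pressure, according to the size of $v_1$:
\[
\int_{\{|v_{*,1}|\ge|v_1|\}}f_*\d v_*\le
\begin{cases}
Z|v_1|^{-1-\beta}&\text{if }|v_1|\le\delta_0,\\
p\,\delta_0^{-2}&\text{if }|v_1|>\delta_0 .
\end{cases}
\]
We insert this in \eqref{eq:Z2}, using $r\le8|v_1|$ in the first case and $r\le1$ in the second. By Lemma~\ref{lem:slow},
\[
Z\le C+CZ\lambda\iint_{\{|v_1|\le\delta_0\}}f|v_1|^{\gamma-1}+Cmp\,\delta_0^{-2}\le C+C\delta_0^{\gamma+\nu-1}Z+Cp\,\delta_0^{-2}.
\]
Since $\gamma+\nu>1$, a small universal $\delta_0$ gives $Z\le C$.

Finally, $1+\beta<\gamma+2s$, so we can choose $a$ strictly between these two numbers. Then
\[
\int|v_1|^af\d v\le p+\sum_{j\ge0}2^{-j(a-1)}\,Y(2^{-j-1})\le p+CZ .
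\]
Together with Lemma~\ref{lem:pressure}, this proves the proposition.
\end{proof}

\section{Proof of the pointwise bound}\label{sec:point}

The result of this section concerns functions of the velocity alone. It assumes no upper bound on the mass, the energy, or the entropy.

\begin{proposition}\label{prop:point}
There is an integer $q_0\ge10$, depending only on $B$, with the following property. Let $q\ge q_0$, $\gamma<a<\gamma+2s$, and $c_0,C_0>0$. Then there is $N>0$, and for every $\Lambda\ge1$ there is $\eps_0>0$, such that the following holds.

Let $f\ge0$ be continuous, with $f\ge c_0$ on $\cB^+$ or on $\cB^-$, and assume that
\[
\int\big(|y_1|^a+y_1^2\big)f(y)\d y\le C_0,\qquad N\le\|f\|_q\le\Lambda .
\]
If $\br v^qf(v)=\|f\|_q$ at some point $v$, then $Q_\eps(f,f)(v)<0$ for all $\eps\in(0,\eps_0]$.
\end{proposition}

\begin{proof}
In this proof only $\eps_0$ depends on $\Lambda$. Set
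\[
U=\br v,\qquad H=f(v),\qquad\tau=\min\big\{1,H^{-\frac1{3+a}}\big\},\qquad S=\{f>H/2\}.
\]
By Chebyshev's inequality,
\begin{equation}\label{eq:Cheb}
\big|S\cap\{|y_1|\ge t\}\big|\le 2C_0H^{-1}t^{-a}\qquad\text{for all }t>0 .
\end{equation}
For $\eta\in(0,\frac18]$, to be chosen, define the core and the truncated weight by
\[
\cC=\{y:\br y<\eta U\},\qquad\omega(y)=\min\{U/\br y,\,1/\eta\}^q .
\]
Outside $\cC$ we have $f\le H\omega$. Let $\kappa\in(0,\frac18]$ be so small that $\omega\ge\frac34$ on $B_{\kappa U}(v)$. This ball does not meet $\cC$, and hence
\[
\frac fH\le\omega+\frac fH\1_{\cC}-\frac14\1_{B_{\kappa U}(v)\setminus S}\qquad\text{in }\R^3 .
\]
We use this bound for $f(v+h)$ in \eqref{eq:Carleman}, and obtain
\begin{equation}\label{eq:split}
\frac{Q_\eps(f,f)(v)}H\le\int f(v+w)\big(P(w)-\cD(w)\big)\d w+E,
\end{equation}
where
\begin{gather*}
P(w)=\int_{h\perp w}\big(\omega(v+h)-1\big)k_\eps\d h+c_\eps|w|^\gamma,\qquad
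\cD(w)=\frac14\int_{h\perp w}\1_{\{|h|<\kappa U,\ v+h\notin S\}}\,k_\eps\d h,\\
E=\frac1H\int f(v+w)\int_{h\perp w}(f\1_\cC)(v+h)\,k_\eps\d h\d w .
\end{gather*}

{\bf Step 1: the core.} Following the large-velocity argument of \cite{IMS20}, we show that
\begin{equation}\label{eq:core}
\int_{\{v+w\in\cC\}}f(v+w)P(w)\d w+E\le-U^\gamma\int_\cC f
\end{equation}
if $q\ge q_0$, and $\eta$ and $\eps$ are small depending on $q$. We may assume $\cC\ne\emptyset$. Then $U\ge8$, and $\frac34U\le|y-v|\le\frac98U$ for all $y\in\cC$.

Let $v+w\in\cC$, $h\perp w$, $|h|\le|w|$, and $t=|h|/U$. Then $|v\cdot h|=|(v+w)\cdot h|\le\eta tU^2$, and $\br{v\pm h}^2=U^2(1+t^2)\pm2v\cdot h$. By Taylor's formula,
\[
\tfrac12\big(\omega(v+h)+\omega(v-h)\big)\le(1+t^2)^{-q/2}+C_q\eta^2t^2 .
\]
For $q^{-1/2}\le t\le2q^{-1/2}$ we have $(1+t^2)^{-q/2}\le1-c$. In view of \eqref{eq:k}, this gives
\[
P(w)\le\big(-cq^s+C_q\eta^2+C\big)U^\gamma\le-2U^\gamma ,
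\]
where $c$ and $C$ do not depend on $q$.

To estimate $E$, we exchange the integrals by \eqref{eq:swap}. If $v+h\in\cC$, $w\perp h$, and $|w|\ge|h|$, then $|v\cdot w|\le\eta U|w|$, and so $\br{v+w}^2\ge U^2+\frac12|w|^2$. Therefore
\[
E\le CU^\gamma\int_{3/4}^\infty t^{\gamma+2s+2}\big(1+\tfrac12t^2\big)^{-q/2}\d t\ \int_\cC f\le U^\gamma\int_\cC f
\]
for $q$ large. This proves \eqref{eq:core}. From now on $q$ and $\eta$ are fixed, and constants may depend on them.

{\bf Step 2: outside the core.} We claim that, for a suitable $\kappa$,
\begin{equation}\label{eq:outer}
\int_{\{v+w\notin\cC\}}f(v+w)\big(P(w)-\tfrac12\cD(w)\big)\d w\le C\tau^{\gamma-a}.
\end{equation}
We have $\omega(v+h)+\omega(v-h)-2\le C\min\{|h|^2/U^2,1\}$. Also, $\br{v+w}\ge\max\{\eta U,|w|-U\}$ if $v+w\notin\cC$. For such $w$, it follows that
\begin{equation}\label{eq:Pf}
P(w)\le C\bar P(w),\qquad\bar P(w):=|w|^\gamma\Big(1+\frac{|w|}U\Big)^{2s},\qquad f(v+w)\le CH\Big(1+\frac{|w|}U\Big)^{-q},
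\end{equation}
with $C$ independent of $\kappa$. Consider the planar annulus
\[
A_w=\{v+h:\ h\perp w,\ \varrho/2<|h|<\varrho\},\qquad\varrho=\kappa\min\{|w|,U\}.
\]
Let $\eps\le\kappa/4$. If $|w|\le\kappa U/(2\eps)$, then the cut-off in \eqref{eq:k} is inactive on $A_w$. If, in addition, at least half of $A_w$ lies outside $S$, then
\[
\cD(w)\ge c|w|^{\gamma+2s}\varrho^{-2s}\ge c\kappa^{-2s}\bar P(w).
\]
We fix $\kappa$ so small that $\cD(w)\ge2P(w)$ for these $w$. It remains to integrate $f(v+w)\bar P(w)$ over the other $w$ with $v+w\notin\cC$. They belong to the following four sets.

(a) $|w|\le\tau$. By \eqref{eq:Pf}, the integral is at most $CH\tau^{3+\gamma}\le C\tau^{\gamma-a}$.

(b) $|w|\ge\kappa U/(2\eps)$. Here $|v+w|\ge|w|/2$ and $\bar P(w)\le C|w|^2$. The integral is at most $C\Lambda\eps^{q-5}$, which is less than one if $\eps_0$ is small.

(c) $|w|\ge\tau$ and $|v_1+w_1|\ge|w|/4$. Since $\gamma<a$ and $\gamma+2s<2$,
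\[
\bar P(w)\le C\tau^{\gamma-a}|w|^a+C|w|^2\le C\tau^{\gamma-a}\big(|v_1+w_1|^a+|v_1+w_1|^2\big).
\]
So the integral is at most $CC_0\tau^{\gamma-a}$.

(d) $|w|\ge\tau$, $|v_1+w_1|<|w|/4$, and more than half of $A_w$ lies in $S$. If $|w_1|\le\frac{\sqrt3}2|w|$, then the coordinate $y_1$ has slope at least $\frac12$ on the plane of $A_w$. Otherwise $|v_1|\ge|w|/2$, and $|y_1|\ge\varrho$ on all of $A_w$. In both cases $|y_1|\ge c\varrho$ on three quarters of $A_w$. Hence a quarter of $A_w$ lies in $S\cap\{|y_1|\ge c\varrho\}$.

By \eqref{eq:Cheb} and the second identity in \eqref{eq:swap}, for fixed $|w|$ this happens only for a set of directions of measure at most $CH^{-1}\varrho^{-3-a}$. By \eqref{eq:Pf}, the integral is thus bounded by
\[
C\int_\tau^\infty t^{2+\gamma}\Big(1+\frac tU\Big)^{2s-q}\min\{t,U\}^{-3-a}\d t\le C\big(\tau^{\gamma-a}+U^{\gamma-a}\big)\le C\tau^{\gamma-a}.
\]
This completes the proof of \eqref{eq:outer}.

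{\bf Step 3: the use of the lower bound.} We show that there is $\tau_0\in(0,1)$ such that
\begin{equation}\label{eq:good}
\int f(v+w)\cD(w)\d w\ge c\,\tau^{-2s}\qquad\text{if }\tau\le\tau_0 .
\end{equation}
Let $\cB$ be the ball on which $f\ge c_0$, and let $\Omega=\{w:\ v+w\in\cB,\ |w|\ge\frac12\}$. Then $|\Omega|\ge c$, and $|w|\asymp U$ on $\Omega$. We now define $A_w$ with the radius $\varrho=KU\tau$, where $K\ge1$ is a large constant. Since $H^{-1}=\tau^{3+a}$, \eqref{eq:Cheb} with $t=\tau$ gives
\[
|S\cap B_\varrho(v)|\le C\tau\varrho^2+C\tau^3\le C\tau\varrho^2 .
\]
By the first identity in \eqref{eq:swap},
\[
\int_\Omega|A_w\cap S|\d w\le\frac{CU}\varrho\,|S\cap B_\varrho(v)|\le\frac CK\varrho^2 .
\]
We fix $K$ so large that $\int_\Omega|A_w\setminus S|\d w\ge c\varrho^2$.

If $\tau_0$ is small, then $\varrho\le\min\{\kappa U,|w|\}$ on $\Omega$. Moreover, $\tau\ge\Lambda^{-1/(3+a)}$, so $\varrho/2\ge\eps|w|$ on $\Omega$ if $\eps_0$ is small. Hence the left-hand side of \eqref{eq:good} is at least $cU^{\gamma+2s}\varrho^{-2s}\ge c\tau^{-2s}$.

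{\bf Step 4: conclusion.} Inserting \eqref{eq:core}, \eqref{eq:outer}, and \eqref{eq:good} in \eqref{eq:split}, we arrive at
\[
\frac{Q_\eps(f,f)(v)}H\le C\tau^{\gamma-a}-c\,\tau^{-2s}\1_{\{\tau\le\tau_0\}}-U^\gamma\int_\cC f .
\]
Since $a-\gamma<2s$, there is $\tau_1\in(0,\tau_0]$ such that this is negative whenever $\tau\le\tau_1$.

If $\tau>\tau_1$, then $H\le\tau_1^{-3-a}$, and so $U^q\ge N\tau_1^{3+a}$. For $N$ large, this forces $\cB\subset\cC$ and, since $\gamma>0$, also $c_0|\cB|U^\gamma>C\tau_1^{\gamma-a}$. The right-hand side is then negative again.
\end{proof}

\section{Proof of the main result}\label{sec:main}

Throughout this section, $\gamma+2s>1$. Let $X_q$ be the Banach space of $I$-tuples of continuous functions with $\br v^qf_i\to0$ at infinity, with the norm $\|\cdot\|_q$.

\subsection{An a priori estimate for the discrete problem}

\begin{lemma}\label{lem:apriori}
For every $q\ge q_0$ there is $N_q\ge\max_j\|M_j\|_q$, depending only on $q$ and universal constants, with the following property. Given $\Lambda$, if $\eps$ is small enough, then every discrete solution $f\in X_q$ with $\|f\|_q\le\Lambda$ satisfies $\|f\|_q\le N_q$.
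\end{lemma}

\begin{proof}
Let $a$ and $C$ be as in Proposition~\ref{prop:macro}. Let $N$ be given by Proposition~\ref{prop:point} with $C_0=C+1$ and $c_0=c_*(C+1)$, and set $N_q=\max\{N,\|M_0\|_q,\|M_1\|_q\}$.

Suppose that there are discrete solutions with $\eps\to0$ and $N_q<\|f^\eps\|_q\le\Lambda$. By Lemma~\ref{lem:limit}, a subsequence converges to an admissible solution. Proposition~\ref{prop:macro} and \eqref{eq:unif} imply that, for small $\eps$,
\[
\lambda_\eps\iint f^\eps\br v^2\le C+1,\qquad\max_{1\le i\le I}\int\big(|v_1|^a+v_1^2\big)f_i^\eps\d v\le C+1 .
\]
By Lemma~\ref{lem:disc}(ii), we also have $f^\eps_i\ge c_0$ on $\cB^+$ or on $\cB^-$.

Choose $i$ and $v$ with $\br v^qf^\eps_i(v)=\|f^\eps\|_q$. Then $f_{i\pm1}^\eps(v)\le f^\eps_i(v)$, and \eqref{eq:disc} gives $\lambda_\eps Q_\eps(f^\eps_i,f^\eps_i)(v)\ge0$. By Proposition~\ref{prop:point}, this is possible for small $\eps$ only if $\lambda_\eps=0$. In that case each $f_i^\eps(v)$ is a convex combination of $f^\eps_0(v)$ and $f^\eps_{I+1}(v)$. Hence $\|f^\eps\|_q\le N_q$, a contradiction.
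\end{proof}

\subsection{Construction of solutions}

\begin{proposition}\label{prop:exist}
There is an admissible solution with $\lambda\iint f=m$ and $\int v_1f\d v\equiv0$, which satisfies $f\le N_q\br v^{-q}$ for all integers $q\ge q_0$.
\end{proposition}

\begin{proof}
{\bf Step 1.} Fix an integer $k\ge q_0$ and let $\Lambda=2N_k$. Choose $\eps\le\min\{1/k,\delta_\Lambda\}$ so small that Lemma~\ref{lem:apriori} applies with this $\Lambda$ for all integers $q\in[q_0,k]$. Given $f\in X_k$ and $t\in[0,1]$, set
\[
J=\min\Big\{1,\int(v_1)_-|f_1|\d v\Big\},\qquad\lambda=\frac{tm}{\max\{\delta_\Lambda,\iint|f|\}}.
\]
We define $g=\mathcal T_tf$ by $g_0=JM_0$, $g_{I+1}=(1-J)M_1$, and
\[
\alpha_+(g_i-g_{i-1})+\alpha_-(g_i-g_{i+1})+\eps\lambda\,g_iL_\eps|f_i|=\eps\lambda\,Q_\eps^+(|f_i|,|f_i|),\qquad1\le i\le I .
\]
For each $v$ this is a tridiagonal linear system. Its matrix is irreducibly diagonally dominant, with positive diagonal and nonpositive off-diagonal entries. It therefore has a nonnegative inverse.

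After division by $\br v$, these matrices range over a compact set of invertible matrices when $v\in\R^3$ and $\|f\|_k\le\Lambda$. Indeed, $\eps\le\alpha_\pm/\br v\le2$ and $0\le L_\eps|f_i|\le C\br v$. By Lemma~\ref{lem:gain}, the functions $g_i$ are locally equicontinuous, depend continuously on $(t,f)$ in the norm $\|\cdot\|_k$, and satisfy $0\le g_i\le C\br v^{\gamma-1-k}$. As $\gamma<1$, the map $(t,f)\mapsto\mathcal T_tf\in X_k$ is continuous and compact on $[0,1]\times\{\|f\|_k\le\Lambda\}$.

Every fixed point of $\mathcal T_t$ is a discrete solution. By Lemma~\ref{lem:apriori}, there is none with $\|f\|_k=\Lambda$. Moreover, $\|\mathcal T_0f\|_k\le N_k<\Lambda$ for all $f$. Hence the Leray--Schauder degree of $\mathrm{Id}-\mathcal T_t$ on the ball $\{\|f\|_k<\Lambda\}$ equals one for $t=0$, and thus for all $t$. In particular, $\mathcal T_1$ has a fixed point in this ball.

By Lemma~\ref{lem:disc}(iii), this discrete solution satisfies $\lambda\iint f=m$. By Lemma~\ref{lem:apriori}, $\|f\|_q\le N_q$ for all integers $q\in[q_0,k]$.

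{\bf Step 2.} We let $k\to\infty$ and apply Lemma~\ref{lem:limit}. The limit is an admissible solution with the stated decay and with $\lambda\iint f=m$. Its outgoing fluxes
\[
O_0=\int(v_1)_-f(0,v)\d v,\qquad O_1=\int(v_1)_+f(1,v)\d v
\]
satisfy $J=\min\{1,O_0\}$. By (A2) with $\varphi=1$,
\[
\int v_1f\d v\equiv J-O_0=O_1-(1-J).
\]
Thus $O_0+O_1=1$. It follows that $O_0\le1$ and $J=O_0$, so the mass flux vanishes.
\end{proof}

\subsection{H\"older regularity}

At this point the conditional theory becomes applicable.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(f,\lambda,J)$ be given by Proposition~\ref{prop:exist}, and put $F=\lambda f$. Since $\lambda\iint f=m$ and $\iint f\le C$, we have $\lambda\ge c$. Also $\lambda\le C$ by Lemma~\ref{lem:pressure}. Hence $F$ is a solution in the sense of Definition~\ref{def:sol}, it has mass $m$, and it satisfies the stated bounds. By (A4), $F\ge c$ on a unit ball of velocities, for every $x$.

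For functions whose mass is bounded above and below and whose energy and entropy are bounded, \cite[Theorem~1]{ADVW00} states that $\|\sqrt F\|_{H^s(B_R)}^2\le C_R(1+D(F))$. Since $F$ is bounded, (A3) gives $F\in L^2_xH^s_{v,\mathrm{loc}}$. We regard $F$ as a time-independent function of three space variables. It is then a bounded weak solution, in the sense of \cite{IS20}, of
\[
\partial_tF+v\cdot\nabla_xF=\mathcal L_{K_F}F+c_b\,F\,(F*|\cdot|^\gamma),
\]
where $K_F$ is the Carleman kernel. The last term is bounded.

The mass density of $F$ is bounded above and below, its pressure tensor is uniformly positive, and all its moments are bounded. Under these hypotheses, \cite[Proposition~1.4]{FRW24} asserts that, after a change of variables centered at any point, $K_F$ satisfies the upper bound, nondegeneracy, coercivity, and cancellation conditions of \cite{IS20}. By \cite[Theorem~1.5]{IS20} (see also \cite[Proposition~6.1]{FRW24}), bounded weak solutions with such a kernel and a bounded source are locally H\"older continuous. This finishes the proof.
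\end{proof}

\section{Existence for \texorpdfstring{$\gamma+2s\le1$}{gamma+2s<=1}}\label{sec:weak}

It remains to remove the condition $\gamma+2s>1$ from the existence statement. To do so, we add a small but more singular term to the kernel.

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
By Theorem~\ref{thm:main}, we may assume $\gamma+2s\le1$. Choose $s'\in(s,1)$ with $1<\gamma+2s'<2$, and let
\[
b^k=b+k^{-1}\theta^{-2-2s'}\1_{\{0<\theta\le\pi/2\}}.
\]
Proposition~\ref{prop:exist} provides admissible solutions $(f_k,\lambda_k,J_k)$ for these kernels, with $\lambda_k\iint f_k=m$ and zero mass flux. Let $\Pi_k$ be the corresponding measures on pairs.

For $0<\theta\le\pi/2$ we have $c\theta^{-2-2s}\le b^k\le C\theta^{-2-2s'}$, uniformly in $k$. Lemmas~\ref{lem:disc} and~\ref{lem:pressure} use only this upper bound and the positivity of the kernel on $[\frac\pi4,\frac\pi2]$. Lemmas~\ref{lem:Hardy} and~\ref{lem:slow} use, in addition, only the lower bound. Hence all their estimates are uniform in $k$, for a fixed $\nu\in(0,2s)$. In particular,
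\[
m\le C\delta^\nu+C\lambda_k\delta^{-2}\qquad\text{for all }\delta>0,
\]
and so $c\le\lambda_k\le C$. Along a subsequence, $\lambda_k\to\lambda>0$ and $J_k\to J$.

{\bf Step 1: weak compactness.} We argue as in \cite{AN98}. Fix $R\ge1$, $x$, and $v\in B_R$. Let $\cB$ be the ball on which $f_k\ge c$, and let
\[
\Sigma=\big\{(v_*,\sigma):\ v_*\in\cB,\ r\ge\tfrac12,\ \tfrac\pi4\le\theta\le\tfrac\pi2\big\}.
\]
This set has measure at least $c$, and on it $B\ge c$ and $v',v_*'\in B_{R+5}$. For fixed $\sigma$, the maps $v_*\mapsto v'$ and $v_*\mapsto v_*'$ are injective there, with Jacobians $\frac18(1\mp\cos\theta)\ge c$. The pressure bound gives $|\{f_k>K\}\cap B_{R+5}|\le C_RK^{-1/3}$.

So, for $K$ large depending on $R$, we have $f_k'f_{k*}'\le K^2$ on half of $\Sigma$. If $f_k(v)$ is large compared with $K$, then on this half the integrand of $D(f_k)$ is at least $cf_k(v)\log f_k(v)$. Therefore
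\[
\int_0^1\int_{B_R}f_k\,(\log f_k)_+\d v\d x\le C_R\Big(1+\int_0^1D(f_k)\d x\Big)\le C_R .
\]
Since $\iint f_k\br v^2\le C$, a subsequence converges weakly in $L^1(\br v\d v\d x)$ to some $f\ge0$. The limit satisfies $\iint f\br v^2\le C$, $\lambda\iint f=m$, and $\int v_1f\d v=0$ for a.e.\ $x$.

{\bf Step 2: products.} Let $\mathcal O=\{v\in\R^3:v_1\ne0\}$ and $\psi\in C_c^\infty(\mathcal O)$. By (A2) with $\varphi=\psi/v_1$ and Lemma~\ref{lem:pressure}, the functions $x\mapsto\int\psi f_k\d v$ are bounded in $BV(0,1)$. They thus converge to $\int\psi f\d v$ in $L^2(0,1)$.

The pressure bounds the mass of $f_k(x,\cdot)$ on compact subsets of $\mathcal O$, uniformly in $x$ and $k$. By the Stone--Weierstrass theorem, $\Pi_k$ converges to $\Pi=\lambda ff_*\d v\d v_*\d x$ against all functions in $C_c([0,1]\times\mathcal O\times\mathcal O)$. In particular, $\int r^2\d\Pi\le C$.

{\bf Step 3: the collision term.} Let $\varphi\in C_c^\infty([0,1]\times\R^3)$. By \eqref{eq:Abound}, replacing $b^k$ with $b$ changes $\cA\varphi$ by at most $Cr^2/k$, which is negligible in the limit. By Step~2, it now suffices to show that the measures $|\cA\varphi|\d\Pi_k$ are tight in $[0,1]\times\mathcal O\times\mathcal O$.

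We apply \eqref{eq:Abound} with $\alpha=1$, and with $\alpha$ slightly below $1-\gamma$. This shows that $|\cA\varphi|/r^2\to0$ uniformly, both as $r\to0$ and as $r\to\infty$. Since $\int r^2\d\Pi_k\le C$, we may restrict to $\eta\le r\le1/\eta$ for some small $\eta>0$.

In this region, \eqref{eq:d} shows that $|v_1|\le\delta$ implies $d\le C_\eta\delta^{1/2}$. By \eqref{eq:Hardy} and \eqref{eq:spheres},
\[
\Pi_k\big(\{\eta\le r\le1/\eta,\ |v_1|\le\delta\}\big)\le C_\eta\,\delta^{\nu/2}\int_{\{r\ge\eta\}}\big(\cE(G)+\|G\|^2_{L^2}\big)\d\mu\le C_\eta\,\delta^{\nu/2}.
\]
Finally, by Lemma~\ref{lem:pressure},
\[
\Pi_k\big(\{|v_1|\ge\delta,\ |v_{*,1}|\ge\delta,\ |v|\ge R\}\big)\le C\delta^{-4}R^{\gamma-1}.
\]
Both bounds also hold with $v$ and $v_*$ exchanged. Choosing $\eta$, then $\delta$, and then $R$, we obtain tightness.

We can therefore pass to the limit in the identity of Definition~\ref{def:sol} for $\lambda_kf_k$. The function $\lambda f$ is a solution of mass $m$, with $J_0=\lambda J$ and $J_1=\lambda(1-J)$.
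\end{proof}

\end{document}
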